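\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ex*}{Example}
\newtheorem*{remark*}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\std}{\xi_{\mathrm{st}}}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\defect}{def}

\title{Non-trivial mapping classes for the standard contact sphere\\ or the standard symplectic space}
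\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n=7,8$ and for all large $n$, we prove that the contactomorphism group of the standard $\Sph^{2n-1}$ and the compactly supported symplectomorphism group of the standard $\R^{2n}$ are not both connected. The proof implants an exotic diffeomorphism of a disc along a family of loose Legendrian spheres. We also obtain smoothly trivial, non-trivial contact mapping classes on simply connected, subcritically fillable manifolds.
\end{abstract}

\section{Introduction}

The first contact manifold for which one would like to understand the map $j_*\colon\pi_0\Cont(V,\xi)\to\pi_0\Diff(V)$ is the standard sphere. Its contact mapping classes are those supported in a Darboux ball, so they can be implanted in every contact manifold of the same dimension. The group $\pi_0\Symp_c(\R^{2n})$ of compactly supported symplectic mapping classes plays the same role in symplectic topology. (Contactomorphisms preserve co-orientations throughout.)

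For $n=2$, the groups $\pi_0\Cont(\Sph^{2n-1},\std)$ and $\pi_0\Symp_c(\R^{2n})$ are trivial, by Eliashberg \cite{Eli} and Gromov \cite{Gro} respectively. For $n\geq3$ it has, to our knowledge, remained possible that they are always trivial; see Casals, Keating and Smith \cite{CKS} and Zhou \cite{Zho} for discussions of their relation to exotic spheres.

The known elements of $\ker j_*$ live on more complicated contact manifolds. Massot and Niederkr\"uger \cite{MN} and Gironella \cite{Gi1,Gi2} give examples in all dimensions, on manifolds with infinite fundamental group. Three-dimensional examples include those of Vogel \cite{Vog}, on an overtwisted sphere, and of Fern\'andez and Mu\~noz-Ech\'aniz \cite{FM}, on connected sums. The work closest to ours is \cite{CKS}, where non-trivial mapping classes are found for \emph{overtwisted} spheres and for \emph{non-standard} symplectic structures on discs.

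In this article we show that, for the standard structures, the theorems of Eliashberg and Gromov do not both extend to high dimensions. Let $\Theta_m$ be the group of homotopy $m$-spheres, and $bP_{m+1}$ the subgroup of those which bound parallelizable manifolds.

\begin{thm}\label{ThmMain}
Let $p\equiv7\bmod8$ be a prime and let $p\leq n\leq\frac{3p-5}{2}$. There is a contactomorphism $\varphi$ of $(\Sph^{2n-1},\std)$, smoothly isotopic to the identity, such that at least one of the following holds.
\begin{enumerate}[label=(\Alph*)]
\item The class of $\varphi$ in $\pi_0\Cont(\Sph^{2n-1},\std)$ has order exactly $p$.
\item There is $\psi\in\Symp_c(\R^{2n})$ whose derivative is non-zero in $\pi_{2n}Sp(2n,\R)$. In particular, $\psi$ is non-trivial in $\pi_0\Symp_c(\R^{2n})$.
\end{enumerate}
If (A) fails and $p$ does not divide $|\Theta_{2n+1}|$, then $\psi$ can be chosen trivial in $\pi_0\Diff_c(\R^{2n})$ and, when $n$ is odd, also of infinite order in $\pi_0\Symp_c(\R^{2n})$.
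\end{thm}

\begin{ex*}
Take $p=n=7$, so that $|\Theta_{15}|=2^7\cdot127$. Either the standard $\Sph^{13}$ has a smoothly trivial contact mapping class of order $7$, or the standard $\R^{14}$ has a smoothly trivial, compactly supported symplectic mapping class of infinite order.
\end{ex*}

The primes $7,23,31,47$ cover $n=7,8$, $23\leq n\leq44$ and $47\leq n\leq68$. By the prime number theorem in arithmetic progressions, there is a suitable $p$ for every large $n$. Hence:

\begin{cor}
For $n=7,8$ and for all sufficiently large $n$, at least one of the groups $\Cont(\Sph^{2n-1},\std)$ and $\Symp_c(\R^{2n})$ is disconnected.
\end{cor}

\begin{remark*}
We are not able to decide which of (A) and (B) holds. In case (A) the phenomenon is a rigid one, unlike that of \cite{Gi1}: we show in Section \ref{SecMain} that $\varphi$ is trivial even as an almost contact mapping class.
\end{remark*}

The construction starts from the identification of the cosphere bundle of $\R^{r+1}$ with $J^1\Sph^r$. A diffeomorphism $f$ supported in a small ball of $\R^{r+1}$ thus lifts to a contactomorphism $\hat f$ supported near the zero section, and $\hat f$ can be implanted along any Legendrian sphere. For a suitable homologically essential sphere, we can show directly that the result is non-trivial:

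\begin{thm}\label{ThmSub}
Let $r\geq5$ and let $(V,\xi)$ be the contact boundary of the subcritical Weinstein manifold $T^*\Sph^r\times\C$, so that $V\cong\Sph^r\times\Sph^{r+1}$. Suppose that $f\in\Diff_c(\R^{r+1})$ defines an element of odd order of $\Theta_{r+2}$ which is not in $bP_{r+3}$. Then $\hat f$, implanted along the zero section of a page $T^*\Sph^r$, is smoothly isotopic to the identity and is non-trivial in $\pi_0\Cont(V,\xi)$.
\end{thm}

Such an $f$ exists when $r+2=2q(q-1)-2$ with $q$ an odd prime \cite{KM,Tod}. The first case is $\Sph^8\times\Sph^9$.

Several ingredients come from earlier work. Cotangent lifts of exotic diffeomorphisms were used by Dimitroglou Rizell and Evans \cite{DE} and by Ekholm, Kragh and Smith \cite{EKS}; the proof of Theorem \ref{ThmSub} follows their method of producing a Lagrangian exotic sphere. The transfer of smooth pseudo-isotopy theory to $1$-jet spaces goes back to Eliashberg and Gromov \cite{EG}, and Eliashberg and Kragh have announced results in this spirit on higher homotopy groups. Samelson products in $U(n)$, and a symplectic version of the Gromoll suspension, appear in \cite{CKS}.

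The new point is to realize such a Samelson product in the standard structure \emph{modulo $p$}. The derivative of a loop of diffeomorphisms of a disc is rationally trivial in the stable orthogonal group, by the signature theorem. However, if $f$ has order $p$, an isotopy from $f^p$ to the identity can have a derivative which is non-zero modulo $p$.

\paragraph{Outline}
Section \ref{SecMain} deduces Theorem \ref{ThmMain} from the existence of a family of contactomorphisms of $\R^{2p-3}$, parametrized by a Moore space, with essential derivative. Section \ref{SecMoore} constructs this family. Section \ref{SecSub} proves Theorem \ref{ThmSub}.

\section{Proof of Theorem \ref{ThmMain}}\label{SecMain}

Fix $p$ and $n$ as in the statement, and let $K=Sp(2n,\R)\simeq U(n)$. We use the following classical facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} For $m\geq3$ and $0<i<2p-3$, the group $\pi_{m+i}(\Sph^m)$ has no $p$-torsion, and it is finite unless $m$ is even and $i=m-1$. The cokernel of the $J$-homomorphism has no $p$-torsion in degrees below $2p(p-1)-2$. See \cite{Tod}.
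\item\label{F2} For $d\geq5$ one has $\pi_0\Diff_c(\R^d)\cong\Theta_{d+1}$ \cite{Cer}. This group is finite, $\Theta_m/bP_{m+1}$ embeds in the cokernel of $J$, and $bP_{m+1}=0$ for even $m$ \cite{KM}.
\item\label{F3} The group $\pi_dO(d)$ has no odd torsion, and it is finite for even $d$. Indeed, $\pi_{d+1}(O/O(d))$ is a finite $2$-group, and $\pi_dO$ is given by Bott periodicity.
\item\label{F4} One has $\pi_{2n}U(n)=\Z/n!$. If $a+b=n+1$, the Samelson product of generators of $\pi_{2a-1}U(n)$ and $\pi_{2b-1}U(n)$ is $(a-1)!\,(b-1)!$ times a generator \cite{Bot}.
\end{enumerate}

For a contact or symplectic manifold $X$, let $G(X)$ be the group of its compactly supported automorphisms. Put $G_e=G(\R^e)$, where $\R^e$ has the standard contact or symplectic structure according to the parity of $e$. As usual, homotopy groups are computed with smooth families having uniformly controlled supports.

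If $X^{2m}$ is symplectic, set $E_X=TX$. If $X^{2m-1}$ is contact, with symplectization $SX$, set $E_X=T(SX)/\R\cong\xi\oplus\C$. A \emph{framing} of $X$ is a trivialization of $E_X$ as a conformally symplectic bundle. A codimension zero embedding $g$ between framed manifolds, preserving their structures, has a conformally symplectic Jacobian matrix. Dividing it by the square root of its conformal factor gives, for $m\leq n$, a map
\[
Dg\colon X\to Sp(2m,\R)\subset K,\qquad D(gh)=(Dg\circ h)\,Dh .
\]
We identify the space of compactly supported maps $\R^e\to K$ with $\Omega^eK$, and obtain $D\colon G_e\to\Omega^eK$ for $e\leq2n$. Since $\R^e$ is contractible, this map is independent of the framing up to homotopy. It induces a homomorphism also on $\pi_0$.

Let $M_j=\Sph^j\cup_p D^{j+1}$ be the Moore space, whose top cell is attached by a map of degree $p$.

\begin{definition}
Let $e+j=2n-1$ with $j\geq1$. A pointed map $\mu\colon M_j\to G_e$ is \emph{essential} if $D\circ\mu$ is homotopic to the collapse $M_j\to\Sph^{j+1}$ followed by a class
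$u\in\pi_{j+1}\Omega^eK=\pi_{2n}K$ which is not divisible by $p$.
\end{definition}

The theorem follows from the next two statements.

\begin{prop}\label{PropMoore}
There is an essential map $M_{2n-2p+2}\to G_{2p-3}$.
\end{prop}

Let $X^+_e=\R^e\times\R$ be the contactization of $\R^e$ if $e$ is even, and its symplectization if $e$ is odd. In the first case $X_e^+$ is the standard $\R^{e+1}$. In the second it is an open subset of it, namely the cone over $\Sph^e$ minus a point.

\begin{lemma}\label{LemmaSusp}
For $2\leq e\leq2n-1$ there is a commutative diagram of fibration sequences
\[
\begin{array}{ccccc}
G(X_e^+)&\longrightarrow&H_e&\longrightarrow&G_e\\
\downarrow{\scriptstyle D}&&\downarrow{\scriptstyle D}&&\downarrow{\scriptstyle D}\\
\Omega^{e+1}K&\longrightarrow&P_e&\longrightarrow&\Omega^eK
\end{array}
\]
in which $P_e$ is weakly contractible.
\end{lemma}

We prove the theorem and then the lemma. Proposition \ref{PropMoore} is proved in Section \ref{SecMoore}.

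\begin{proof}[Proof (Theorem \ref{ThmMain})]
The connecting map of the upper row, followed by extension by the identity, gives $\partial\colon\Omega G_e\to G_{e+1}$. Under $D$, it corresponds to a weak equivalence $\Omega\Omega^eK\to\Omega^{e+1}K$. For $j\geq2$ the space $M_j$ is the suspension of $M_{j-1}$, so $\partial$ turns an essential map $M_j\to G_e$ into an essential map $M_{j-1}\to G_{e+1}$. Starting from Proposition \ref{PropMoore}, we reach an essential map
\[
\mu\colon M_1\to G_{2n-2},
\]
with associated class $u\in\pi_{2n}K$. Let $\gamma=\mu|_{\Sph^1}$, and choose $\varphi\in G_{2n-1}$ in the class $\partial[\gamma]$. We regard $\varphi$ as a contactomorphism of $\Sph^{2n-1}=\R^{2n-1}\cup\{\infty\}$.

Since $\gamma^p$ is null-homotopic, $\varphi^p$ is trivial in $\pi_0G_{2n-1}$. By \ref{F1} and \ref{F2}, $\Theta_{2n}$ has no $p$-torsion. Hence $\varphi$ is smoothly isotopic to the identity.

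Suppose that (A) fails, so that $\varphi$ is contact-isotopic to the identity on the sphere. Recall that
\[
\Cont(\Sph^{2n-1},\std)\simeq U(n)\times G_{2n-1}
\]
(compare Casals and Sp\'a\v cil \cite{CS}). Indeed, the space of germs at $\infty$ of contact embeddings into the sphere retracts, by rescaling, onto the unitary frame bundle of $\std$, on which $U(n)$ acts simply transitively. Thus $\varphi$ is trivial in $\pi_0G_{2n-1}$. As $X^+_{2n-2}=\R^{2n-1}$, this means that $\gamma$ lifts to a based \emph{loop} $\tilde\gamma$ in $H_{2n-2}$.

The $2$-cell of $\mu$ is a null-homotopy of $\gamma^p$. Lift it to a homotopy in $H_{2n-2}$ from $\tilde\gamma^p$ to a loop $\lambda$ in the fiber $G_{2n-1}$. The loop $D\tilde\gamma$ bounds a disc in $P_{2n-2}$. Gluing $p$ copies of this disc to the image under $D$ of the lifted homotopy gives a disc bounded by $D\lambda$. Its projection to $\Omega^{2n-2}K$ is a sphere, made of the $2$-cell of $D\mu$ and $p$ copies of a null-homotopy of $D\gamma$. For one choice of null-homotopy such a sphere represents $u$, and another choice changes it by a multiple of $p$. Therefore
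\[
[D\lambda]=\pm u\neq0\quad\text{in }\pi_{2n}K/p .
\]
Choose $\psi\in G_{2n}$ in the class $\partial[\lambda]$. Then $[D\psi]=\pm[D\lambda]$, which proves (B).

If $p$ does not divide $|\Theta_{2n+1}|$, replace $\psi$ by its $|\Theta_{2n+1}|$-th power. It becomes smoothly trivial, and $[D\psi]$ is still not divisible by $p$.

Assume in addition that $n$ is odd, and invert $2$ in all homotopy groups of Lie groups. The homotopy groups of $SO/SO(2n)$ and of $SO/U$ then vanish in degrees $2n+1$ and $2n+2$, so
\[
\pi_{2n+1}(SO(2n),U(n))\cong\pi_{2n+1}(SO,U(n))\cong\pi_{2n+1}(U,U(n))=\Z[\tfrac12].
\]
The derivative of a smooth isotopy from the identity to $\psi$ defines an element of this group. It is independent of the isotopy, because a loop in $\Diff_c(\R^{2n})$ has zero derivative in $\pi_{2n+1}SO(2n)\cong\pi_{2n+1}SO$; see the sentence after \eqref{EqDefect}. We get in this way a homomorphism from the smoothly trivial classes in $\pi_0G_{2n}$ to $\Z[\frac12]$. Its value on $\psi$ is non-zero, as its boundary is $[D\psi]$. Hence $\psi$ has infinite order.
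\end{proof}

\begin{remark*}
The compactly supported almost contact mapping classes of $\R^{2n-1}$ which are smoothly trivial form the cokernel of
\[
\pi_1\Diff_c(\R^{2n-1})\to\pi_{2n}\bigl(SO(2n)/U(n)\bigr).
\]
This map factors through the finite $2$-group $\pi_{2n}SO(2n)$, and the quotient of the target by the image of that group embeds in $\pi_{2n-1}U(n)=\Z$. So the cokernel has no odd torsion, and $\varphi$ is trivial as an almost contact mapping class.
\end{remark*}

\begin{proof}[Proof (Lemma \ref{LemmaSusp})]
Each $g\in G_e$ lifts to an automorphism
\[
\tilde g(x,s)=(g(x),s-h(x))
\]
of $X_e^+$, with $h$ compactly supported. Here $h$ is the logarithm of the conformal factor if $e$ is odd. If $e$ is even, it is the primitive of $g^*\beta-\beta$, where $\beta$ is the standard Liouville form. For the framing of $X_e^+$ induced by that of $\R^e$, we have $D\tilde g(x,s)=Dg(x)$ in $K$.

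Let $H_e$ be the group of automorphisms of $X_e^+$ which are supported in some $C\times[c,\infty)$, with $C$ compact, and which agree with some $\tilde g$ for large $s$. The homomorphism $H_e\to G_e$ has kernel $G(X_e^+)$.

A family of isotopies $g_t$ in $G_e$ is generated by compactly supported Hamiltonians. Multiply the Hamiltonians of $\tilde g_t$ by a function of $s$ equal to $0$ for $s\leq0$ and to $1$ for $s\geq1$. The resulting flows lie in $H_e$ and project to $g_tg_0^{-1}$. This proves the homotopy lifting property.

Let $P_e$ be the space of maps $\R^e\times\R\to K$ which are supported in some $C\times[c,\infty)$ and are independent of $s$ for large $s$. Restriction to large $s$ is the path fibration of $\Omega^eK$, and the diagram commutes.
\end{proof}

\section{Families from exotic spheres and loose Legendrians}\label{SecMoore}

In this section we prove Proposition \ref{PropMoore}. Put
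\[
d=p-1,\quad r=p-2,\quad j=2n-2p+2,\quad a=\tfrac{p+1}{2},\quad b=n+1-a .
\]
The bounds on $n$ give
\begin{equation}\label{EqNum}
2\leq j\leq p-3,\qquad a\leq b\leq r,\qquad r+j=2b-1,\qquad p+r+j=2n .
\end{equation}
An exotic sphere provides a class in $\pi_{2a-1}K$ (Section \ref{SubExotic}), and a family of Legendrian spheres provides a class in $\pi_{2b-1}K$ (Section \ref{SubLeg}). We combine them in Section \ref{SubImplant}, and show in Section \ref{SubProof} that the resulting derivative is their Samelson product modulo $p$.

\subsection{An exotic diffeomorphism of order $p$}\label{SubExotic}

Consider pairs $(f,A)$, where $f\in\Diff_c(\R^d)$ and $A=(A_t)_{t\in[0,1]}$ is a path of compactly supported maps $\R^d\to GL_d(\R)$ from the constant map $I$ to the Jacobian $df$. They form a group under
\[
(f,A)(f',A')=\bigl(ff',(A_t\circ f')A'_t\bigr).
\]
Let $\Gamma$ be its group of components. Conjugating by translations and dilations, we can represent any class with support in any given ball. In particular, $\Gamma$ is abelian. There is an exact sequence
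\[
\pi_pO(d)\longrightarrow\Gamma\longrightarrow\pi_0\Diff_c(\R^d)\longrightarrow\pi_dO(d),
\]
whose first map sends $\delta$, viewed as a loop of compactly supported maps, to $[\Id,\delta]$.

\begin{lemma}\label{LemmaExotic}
There are $[f,A]\in\Gamma$ and $\delta\in\pi_pO(d)$ such that:
\begin{enumerate}
\item $p\,[f,A]=[\Id,\delta]$;
\item the complexification of $\delta$ is prime to $p$ in $\pi_pU(n)=\Z$;
\item the image of $\delta$ in $\pi_p(\mathrm{Map}(\Sph^r,\Sph^r),\Id)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=4k-1$. The group $bP_{4k}$ is cyclic, and its order $N$ is divisible by $2^{2k-1}-1$ \cite{KM}. Since $p\equiv7\bmod8$, the number $2$ is a square modulo $p$, so $2^{2k-1}=2^{(p-1)/2}\equiv1\bmod p$. Thus $p$ divides $N$.

Let $\Sigma$ be a homotopy sphere bounding a parallelizable manifold of signature $8N/p$. It has order $p$. Let $f$ be a corresponding diffeomorphism. By \ref{F3} we can choose a path $A$, and by exactness there is a $\delta$ satisfying point 1.

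If $Y$ is a closed stably framed $p$-manifold, some multiple $mY$ bounds a stably framed manifold $W$. Set
\[
\defect(Y)=\sign(W)/m\in\Q .
\]
This is well defined, because closed stably framed manifolds have zero signature, and it is additive under connected sums. A pair $(f,A)$ determines a stably framed homotopy sphere: cut $\Sph^p$ along a hypersurface disc, reglue by $f$, and use $A$ to glue the standard stable framing. Products correspond to connected sums, so we obtain a homomorphism $\defect\colon\Gamma\to\Q$.

Let $\nu$ be the order of the image of $J$ on $\pi_pO=\Z$. The standard sphere with framing $\nu$ bounds a framed manifold, whose signature is $\pm8N$ by \cite[Section 7]{KM}. So, for a suitable generator of $\pi_pO$, every $\epsilon\in\pi_pO(d)$ with stable class $\epsilon_{\mathrm{st}}\in\Z$ satisfies
\begin{equation}\label{EqDefect}
\defect[\Id,\epsilon]=\frac{8N}{\nu}\,\epsilon_{\mathrm{st}} .
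\end{equation}
(This formula holds for every $k\geq2$, and shows in particular that loops in $\Diff_c(\R^{4k-2})$ have zero derivative in $\pi_{4k-1}O$.)

The framing of $\Sigma$ given by $A$ differs from the bounding one by some $l\in\pi_pO$. Hence $\defect[f,A]=8N/p+8Nl/\nu$, and point 1 gives
\[
\delta_{\mathrm{st}}=\nu+pl .
\]
As $p<2p-3$, the number $\nu$ is prime to $p$ by \ref{F1}. Complexification $\pi_pO\to\pi_pU=\pi_pU(n)$ is multiplication by $\pm1$ or $\pm2$. This proves point 2.

Finally, $r$ is odd, so $\pi_p(\Sph^r)$ and $\pi_{p+r}(\Sph^r)$ are finite of order prime to $p$, by \ref{F1}. The evaluation fibration shows that the same is true of the group in point 3. We achieve point 3 by multiplying $[f,A]$ and $\delta$ by its order.
\end{proof}

\subsection{A family of Legendrian spheres}\label{SubLeg}

The cosphere bundle of $\R^d$ is $\R^d\times\Sph^r$, with contact form $\langle v,dx\rangle$. The substitution
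\begin{equation}\label{EqHodo}
z=\langle x,v\rangle,\qquad \eta=x-zv
\end{equation}
identifies it with $(J^1\Sph^r,dz-\langle\eta,dv\rangle)$. If $B\subset\R^d$ is a small open ball around the origin, then $B\times\Sph^r$ is a small neighborhood of the zero section. We frame it by $(\partial_{x_i},|\varpi|\partial_{\varpi_i})$, where $(x,\varpi)$ are the coordinates on its symplectization $T^*B\setminus0$.

\begin{lemma}\label{LemmaLeg}
For $B$ small enough, there are contact embeddings $e_y\colon B\times\Sph^r\to\R^{2r+1}$, depending smoothly on $y\in\Sph^j$, with the following property. If $*\in\Sph^j$ is the base point, the map
\[
(x,v,y)\mapsto De_y(x,v)\,De_*(x,v)^{-1}
\]
is homotopic to the collapse $B\times\Sph^r\times\Sph^j\to\Sph^r\wedge\Sph^j$ followed by a class $\rho_0\in\pi_{2b-1}K=\Z$ which is prime to $p$.
\end{lemma}

\begin{proof}
A formal Legendrian embedding is a smooth embedding, together with a homotopy through monomorphisms from its differential to a Lagrangian monomorphism into the contact distribution. We use the parametric h-principle of Murphy \cite{Mur}, valid for Legendrians of dimension at least $2$. It says that a family of formal Legendrian embeddings over a disc, which has a fixed loose chart and is genuine over the boundary, is homotopic relative to the boundary to a family of genuine Legendrian embeddings.

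Let $St=SO(2r+1)/SO(r+1)$ be the Stiefel manifold of $r$-frames in $\R^{2r+1}$. It contains $U(r)$ as the set of Lagrangian frames of $\C^r$. There is a fibration
\[
\Sph^{p-1}\to St\to SO(2r+1)/SO(p),
\]
whose base has finite $2$-groups as homotopy groups in degrees below $2p+1$. By \eqref{EqNum} and \ref{F1}, the group $\pi_{r+j}(St)$ is therefore finite of order prime to $p$. Moreover, $b\leq r$ gives $\pi_{2b-1}U(r)=\pi_{2b-1}K=\Z$. We can thus choose $\rho_0$ prime to $p$ which is null-homotopic in $St$.

Take a loose Legendrian sphere $\ell_*\colon\Sph^r\to\R^{2r+1}$, and a disc $\Delta\subset\Sph^r$ away from a loose chart. Represent $\rho_0$ on $\Delta\times D^j$, relative to the boundary, and use it to rotate $d\ell_*$. The null-homotopy in $St$ makes this a family of formal Legendrian embeddings, all with underlying embedding $\ell_*$. Murphy's theorem gives Legendrian embeddings $\ell_y$, for $y\in D^j/\partial D^j=\Sph^j$, such that
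\[
(d\ell_y\otimes\C)(d\ell_*\otimes\C)^{-1}
\]
is homotopic to the collapse followed by $\rho_0$.

The choices in the Legendrian neighborhood theorem form a contractible space, so the $\ell_y$ extend to a family $e_y$ over $\Sph^j$. A symplectic bundle isomorphism is determined up to homotopy by its restriction to a Lagrangian subbundle. Applying this to the tangent bundle of the cone over $\{0\}\times\Sph^r$ gives the required property.
\end{proof}

\subsection{Implanting the lifts}\label{SubImplant}

Let $\F$ be the homotopy fiber of $D\colon G_{2r+1}\to\Omega^{2r+1}K$. Its points are pairs $(g,C)$, where $C$ is a path from the constant map to $Dg$. It is a group, with the product of Section \ref{SubExotic}. The pairs $(\Id,C)$ give a homomorphism
\[
\iota\colon\pi_{2n}K=\pi_{j+1}\Omega^{2r+1}K\longrightarrow\pi_j\F .
\]
Translations in the Reeb direction of $\R^{2r+1}$ preserve the standard framing and displace any compact set from any other. Hence $\pi_0\F$ acts trivially on $\pi_j\F$.

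For $A\in GL_d(\R)$ and a symmetric matrix $S$, write
\[
A\cdot v=\frac{A^{-T}v}{|A^{-T}v|},\qquad
L(A)=\begin{pmatrix}A&0\\0&A^{-T}\end{pmatrix},\qquad
R(S)=\begin{pmatrix}I&0\\S&I\end{pmatrix}.
\]
On $O(d)$, the map $L$ is complexification.

Let $(f,A)$ be any pair as in Section \ref{SubExotic}, supported in $B$. The lift of $f$ is the contactomorphism $\hat f(x,v)=(f(x),df(x)\cdot v)$. Its symplectization is the cotangent lift of $f$, which preserves the vertical Lagrangian distribution. Therefore
\[
D\hat f=L(c\,df)\,R(S),
\]
where $c=|df^{-T}v|^{1/2}$ and the symmetric matrix $S(x,v)$ is determined by $f$. Outside the support of $f$ we have $c=1$ and $S=0$.

Put $\rho_y=De_y$, and define on $B\times\Sph^r$
\begin{align*}
F_t(x,v)&=\bigl((1-t)x+tf(x),\;A_t(x)\cdot v\bigr),\\
C_{y,t}&=(\rho_y\circ F_t)\;L(c^tA_t)\,R(tS)\;\rho_y^{-1}.
\end{align*}
The map $C_{y,t}$ is the identity matrix for $t=0$, and also outside the support of $(f,A)$. By the chain rule, $C_{y,1}=D(e_y\hat fe_y^{-1})\circ e_y$. Extending by the identity, we obtain elements
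\[
Z_y(f,A)=\bigl(e_y\hat fe_y^{-1},\;(C_{y,t}\circ e_y^{-1})_t\bigr)\in\F,
\]
which depend continuously on $y$ and on $(f,A)$. Set
\[
\zeta\colon\Gamma\to\pi_j\F,\qquad\zeta[f,A]=\bigl[\,y\mapsto Z_y(f,A)\,Z_*(f,A)^{-1}\bigr].
\]
This is a homomorphism. Indeed, two classes can be represented with disjoint supports, each $Z_y$ is multiplicative on such representatives, and $\pi_0\F$ acts trivially on $\pi_j\F$.

\subsection{Proof of Proposition \ref{PropMoore}}\label{SubProof}

\begin{lemma}\label{LemmaSamelson}
For $\delta$ as in Lemma \ref{LemmaExotic}, one has $\zeta[\Id,\delta]=\iota(u)$ for some $u\in\pi_{2n}K$ which is not divisible by $p$.
\end{lemma}

\begin{proof}[Proof (Proposition \ref{PropMoore})]
Take $[f,A]$ from Lemma \ref{LemmaExotic}. Then
\[
p\,\zeta[f,A]=\zeta[\Id,\delta]=\iota(u).
\]
So a representative $\Sph^j\to\F$ of $\zeta[f,A]$ extends over the complement of an open disc in the top cell of $M_j$, in such a way that the boundary of the disc maps to pairs $(\Id,C)$ and represents $u$. Project this map to $G_{2r+1}=G_{2p-3}$, and extend it over the disc by the identity element. Call the result $\mu\colon M_j\to G_{2p-3}$.

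The paths $C$ contract $D\mu$ outside the disc. Extending this homotopy over the disc produces there the class $\pm u$. Hence $\mu$ is essential.
\end{proof}

\begin{proof}[Proof (Lemma \ref{LemmaSamelson})]
Let $Q\cong\Sph^p$ be the one-point compactification of $B\times(0,1)$, with points $q=(x,t)$, and view $\delta$ as a pointed map $Q\to O(d)$. For the pair $(\Id,\delta)$, the map $C$ becomes
\begin{equation}\label{EqXi}
\Xi(q,v,y)=\rho_y\bigl(x,\delta(q)v\bigr)\;L(\delta(q))\;\rho_y(x,v)^{-1}.
\end{equation}
This is a pointed map to $K$ from
\[
T=Q\wedge(\Sph^r\times\Sph^j)_+\simeq\Sph^p\vee\Sph^{p+j}\vee\Sph^{p+r}\vee\Sph^{2n}.
\]

The embeddings $e_y$ define a collapse map
\[
\kappa\colon\Sph^{2r+2}\wedge\Sph^j_+\to T,
\]
of degree $\pm1$ on the top cell. Here $\Sph^{2r+2}$ compactifies $\R^{2r+1}\times(0,1)$. The source of $\kappa$ is equivalent to $\Sph^{2r+2}\vee\Sph^{2n}$. Choose a class $s$ in its $2n$-th homotopy group which has degree one on the top cell and projects to zero on $\Sph^{2r+2}$. The factor $Z_*^{-1}$ in the definition of $\zeta$ is independent of $y$, so it vanishes on $s$. Therefore
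\[
\zeta[\Id,\delta]=\iota(u),\qquad u=\Xi_*(\kappa_*s).
\]

We now simplify $\Xi$. Formula \eqref{EqXi} defines a pointed map on $T$ for any map $\rho\colon B\times\Sph^r\times\Sph^j\to K$, and for any pointed family of self-maps of $\Sph^r$ in place of $v\mapsto\delta(q)v$. We may thus deform these two pieces of data.

By point 3 of Lemma \ref{LemmaExotic}, we can replace $\delta(q)v$ by $v$. By Lemma \ref{LemmaLeg}, we can replace $\rho_y(x,v)$ by $\rho_0(v\wedge y)\,\sigma(v)$, where $\sigma\colon\Sph^r\to K$ is a pointed map. The maps $\sigma L(\delta)\sigma^{-1}$ and $L(\delta)$, defined on $Q\wedge\Sph^r_+$, agree on $Q$. They are homotopic, because their difference lies in $\pi_{p+r}K=\pi_{2p-2}U(n)=0$. Altogether,
\[
\Xi\simeq\rho_0\,L(\delta)\,\rho_0^{-1}=[\rho_0,L(\delta)]\cdot L(\delta).
\]

Pointwise multiplication in $K$ induces addition on homotopy groups, so we can evaluate the two factors on $\kappa_*s$ separately. The commutator is the collapse $T\to\Sph^{2n}$ followed by the Samelson product $\langle\rho_0,L(\delta)\rangle$. The second factor passes through $Q=\Sph^p$. Since $p$ is odd and $0<2n-p\leq2p-5$, the group $\pi_{2n}(\Sph^p)$ is finite of order prime to $p$, by \ref{F1}. Hence
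\[
u=\pm\langle\rho_0,L(\delta)\rangle\quad\text{in }\pi_{2n}K/p .
\]

The classes $L(\delta)\in\pi_{2a-1}K$ and $\rho_0\in\pi_{2b-1}K$ are prime to $p$, and so is $(a-1)!\,(b-1)!$, because $a,b<p$. On the other hand $n\geq p$, so $\pi_{2n}K/p=\Z/p$. By \ref{F4}, $u$ is non-zero in this group.
\end{proof}

\section{Proof of Theorem \ref{ThmSub}}\label{SecSub}

In this section $r$ is as in Theorem \ref{ThmSub} and $d=r+1$. Use coordinates $(v,\eta,w)$ on $W=T^*\Sph^r\times\C$, with Liouville form $-\langle\eta,dv\rangle+\frac12|w|^2d(\arg w)$. The part $\{w\neq0\}$ of the ideal boundary $V$ is represented by $\{|w|=1\}$. There the contact form is $dz-\langle\eta,dv\rangle$, where $z=\frac12\arg w$. For a small ball $B$, formula \eqref{EqHodo} embeds $B\times\Sph^r$ in the region $|\arg w|<\pi/4$ of $V$, and we implant $\hat f$ there.

The theorem is the combination of the following two lemmas.

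\begin{lemma}\label{LemmaSmooth}
If $f$ has odd order in $\pi_0\Diff_c(\R^d)$, then $\hat f$ is smoothly isotopic to the identity.
\end{lemma}

\begin{lemma}\label{LemmaRigid}
If $\hat f$ is contact-isotopic to the identity in $V$, then the homotopy sphere $\Sigma_f$ defined by $f$ lies in $bP_{r+3}$.
\end{lemma}

\begin{proof}[Proof (Lemma \ref{LemmaSmooth})]
By \ref{F3} there is a path $A_t$, supported in $B$, from $I$ to $df$. The diffeomorphisms $(x,v)\mapsto(f(x),A_t(x)\cdot v)$ join $f\times\Id$ to $\hat f$. So it is enough to show that $f\times\Id$ is trivial in $\pi_0\Diff_\partial(D^d\times\Sph^r)$.

Extend $f\times\Id$ by the identity to $\Sph^{2r+1}=\partial(D^d\times D^d)$. It then extends over the ball, so it is isotopic to the identity on the sphere \cite{Cer}. By isotopy extension, the kernel of
\[
\pi_0\Diff_\partial(D^d\times\Sph^r)\to\pi_0\Diff(\Sph^{2r+1})
\]
is the fundamental group of the space of framed long embeddings $\R^r\to\R^{2r+1}$. Here we use that a loop in $\Diff_c(\R^{2r+1})$ can be supported away from $\R^r$.

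The space of unframed long embeddings is $(r-2)$-connected; see Budney \cite{Bud}. The kernel is therefore $\pi_1\Omega^rSO(d)=\pi_dSO(d)$, which has no odd torsion by \ref{F3}. Since $f\times\Id$ has odd order, it is trivial.
\end{proof}

\begin{proof}[Proof (Lemma \ref{LemmaRigid})]
We use the following result, stated in \cite{DE} and based on work of Abouzaid \cite{Abo}, of Abouzaid and Kragh, and of Ekholm and Smith: a Lagrangian homotopy sphere in $T^*\Sph^m$ which meets some cotangent fiber transversely in exactly one point lies in $bP_{m+1}$.

By Cerf's pseudo-isotopy theorem \cite{Cer}, we may assume that $f(x',z)=(f_z(x'),z)$ preserves the last coordinate. Let $v_0\in\Sph^r$ be the last basis vector. Then $\hat f$ preserves $B\times\{v_0\}$, where it acts by $f$ and has conformal factor $1$.

Lift a contact isotopy from the identity to $\hat f$ to the symplectization of $V$, and cut off its Hamiltonian near the skeleton of $W$. We obtain a symplectomorphism $\Psi$ of $W$ which agrees with the symplectization of $\hat f$ outside a compact set. Outside that set, the support of $\Psi$ lies in $\{|\arg w|\leq\pi/4,\ |\eta|\leq|w|^2\}$, and on this region
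\begin{equation}\label{EqPsi}
\Psi(v_0,\eta,w)=\bigl(v_0,\;|w|^2f_z(\eta/|w|^2),\;w\bigr),\qquad z=\tfrac12\arg w .
\end{equation}

Let $\Lambda=T^*_{v_0}\Sph^r\times i\R\cong\R^d$, and let $\tau_c$ be the translation $w\mapsto w+c$. For $c_0$ large, consider the Lagrangian embeddings
\[
g_c=\tau_{-c}\circ\Psi\circ\tau_c|_\Lambda,\qquad c\in[-c_0,c_0].
\]
By the description of the support of $\Psi$, they all agree with the inclusion outside a fixed compact set, and $g_{-c_0}$ is the inclusion. By \eqref{EqPsi}, $g_{c_0}$ is a diffeomorphism of $\Lambda$. It is conjugate to $f$ through the coordinates $(\eta/|w|^2,z)$ on $\tau_{c_0}\Lambda$.

Now $W=T^*(\Sph^r\times\R)$ is an open subset of $T^*\R^d$, and $\Lambda$ is a whole cotangent fiber. A linear symplectic change of coordinates and a translation make $\Lambda$ the zero section. Reparametrize $g_c$ to be stationary for large $|c|$. Since $H^1_c(\R^d)=0$, this Lagrangian isotopy is generated by compactly supported functions $h_c$ on $\Lambda$. With the appropriate sign of $h_c$, its suspension
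\[
(x,c)\mapsto\bigl(g_c(x),c,h_c(x)\bigr)
\]
is an embedded Lagrangian in $T^*\R^{d+1}$ which coincides with the zero section outside a compact set.

Completing it by the zero section of $T^*\Sph^{d+1}$ gives a Lagrangian diffeomorphic to $\Sigma_f$. It meets the fiber over $\infty$ transversely in one point. Hence $\Sigma_f\in bP_{d+2}=bP_{r+3}$.
\end{proof}

\end{document}
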